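\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}

\begin{document}
\title{Sharp rates of decay for extension operators on convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find the optimal rate of decay in weighted $L^2$ extension estimates for
$\eta$-dimensional measures and positively curved $C^2$ hypersurfaces in $\R^n$,
for all $\eta$ if $n$ is odd and for $\eta\geq n/2$ if $n$ is even. In $\R^3$
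and $\R^5$ this also settles the problem for the paraboloid.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq3$, and let $S\subset\R^n$ be a compact piece of a $C^2$ hypersurface
with definite second fundamental form. We call such an $S$ \emph{positively
curved}, and write $\sigma$ for its surface measure. This paper concerns the
supremum $\gamma_S(\eta)$ of the exponents $\gamma$ such that
\begin{equation}\label{main}
\int_{\mathbb{B}}|\widehat{gd\sigma}(Rx)|^2d\mu(x)\leq \frac{C}{R^{\gamma}}\,
c_\eta(\mu)\,\|g\|_{L^2(S)}^2,\qquad
c_\eta(\mu)=\sup_{x,\,r>0}\frac{\mu(B(x,r))}{r^\eta},
\end{equation}
for all $g$, all $R\geq1$ and all measures $\mu$ on the unit ball $\mathbb{B}$.
Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV} bounded this exponent
from above for the paraboloid, using special solutions of the Schr\"odinger
equation. For $\frac{n-1}2<\eta<n$ put
\begin{equation}\label{Gamma}
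\Gamma(\eta)=\min\left\{\frac{k\eta+n-1}{k+2},\ \frac{k\eta+n-1-k}{k+1}\right\},
\qquad k=\lfloor\eta\rfloor .
\end{equation}
We show that $\gamma_S(\eta)\geq\Gamma(\eta)$ for every positively curved $S$,
and that equality holds for some such $S$ whenever $\eta\geq\lfloor n/2\rfloor$.

Section 2 contains the examples, and Section 3 an entropy inequality for a
random point on a random line. In Section 4 we state the results, compare them
with earlier work, prove them, and apply them to the divergence sets of
solutions to the Schr\"odinger equation.

\subsubsection*{Notation} We set $d=n-1$ and write points of $\R^n$ as
$z=(x,t)\in\R^d\times\R$. Up to a harmless density and a reflection, the
extension operator for the graph of $-\phi$ is
$$
Eg(x,t)=\int e^{2\pi i(x\cdot\xi-t\phi(\xi))}g(\xi)\,d\xi .
$$
Unless we say otherwise, $C$ and the constants in $\lesssim$, $\sim$ and
$O(\cdot)$ depend only on $n$. Planes are affine.

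\section{Special solutions}\label{special}
The solutions of \cite{BBCRV} are large near a lattice which is much sparser in
time than in space. By perturbing the paraboloid we can use a cubic lattice
instead. The random perturbation below follows Cairo and Zhang \cite{CZ}. The
use of a lattice in only some of the variables is due to Bourgain \cite{B16} and
Du \cite{Du}.

\begin{lemma}\label{example}
Let $1\leq k\leq d$ be an integer, $d-k\leq\eta\leq n$ and $0<s<1$, and suppose
that
\begin{equation}\label{cond}
(k+2)s\leq\min\{2\eta-d,\ \eta+k+1-d\}.
\end{equation}
Then $\gamma_S(\eta)\leq\eta-s$ for some positively curved $S$.
\end{lemma}

\begin{proof}
For large $R$ put $\theta=R^{-(1-s)/2}$ and $N=\theta^{-(k+2)/(k+1)}$. Let
$0<\beta<1$, and let $\psi$ be close to $|\zeta|^2/2$ in $C^2(\R^k)$. Choose
$\sim\theta^{-k}$ points $\omega\in B(0,1/2)$ which are $10\theta$-separated,
and set
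$$
U_\omega=\{(\zeta,r)\in\R^{k+1}:|\zeta-\omega|<\theta,\ |r+\psi(\zeta)|<\beta\theta^2\}.
$$
Let $\Lambda$ be a uniformly random rotation of $N^{-1}\Z^{k+1}$, let $\Lambda'$
be a uniformly random translate of $\Lambda$, and let
$Z=\#(\Lambda'\cap U_\omega)$. Whatever the rotation, the mean of $Z$ is
$N^{k+1}|U_\omega|\sim\beta$. The set $U_\omega-U_\omega$ lies in
$B(0,C\theta)$ and within $C\theta^2$ of a hyperplane through $0$. Hence
$$
\frac{\Ex Z^2}{\Ex Z}\leq\Ex\,\#\big(\Lambda\cap(U_\omega-U_\omega)\big)
\lesssim1+\sum_{\substack{l\in N^{-1}\Z^{k+1}\\0<|l|\leq C\theta}}\frac{\theta^2}{|l|}\lesssim1,
$$
and $\Prob(Z>0)\gtrsim\beta$ by Cauchy--Schwarz. So some $\Lambda'$ meets
$\gtrsim\beta\theta^{-k}$ of the sets $U_\omega$. By adding to $\psi$ bumps of
height at most $\beta\theta^2$ supported in the balls $B(\omega,2\theta)$, we
make the graph of $-\psi$ pass through one point of $\Lambda'$ in each of these
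sets. The perturbation has $C^2$ norm $O(\beta)$.

Let $c$ be a small constant. Starting from $|\zeta|^2/2$, we perform this
construction successively with $\beta_j=c2^{-j}$ and $R=R_j$. We let $R_j$ grow
so fast that $\beta_j\geq1/\log R_j$, and that the perturbations after the $j$th
add up to less than $c/R_j$ in the supremum norm. Call the limit $\psi$, and let
$S$ be the graph of $-\phi$ over the unit ball, where
$\phi(\xi',\xi'')=\psi(\xi')+|\xi''|^2/2$ on $\R^k\times\R^{d-k}$. This $S$ is
positively curved.

Fix $R=R_j$. Let $g$ be the characteristic function of the union of the sets
$B(\zeta,c/R)\times B(0,cR^{-1/2})$, where $\zeta$ runs over the projections to
$\R^k$ of the lattice points chosen at stage $j$. With $\Lambda^*$ the dual
lattice, let
$$
\Omega=\{(x',x'',t):\dist\big((x',t),\Lambda^*\cap B(0,R/4)\big)<c,\ |x''|<R^{1/2}\}.
$$
At any point of $\Omega$ the phase in $Eg$ is constant modulo $\Z$ on the
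support of $g$, up to an error $O(c)$. So $|Eg|\gtrsim\int g$ there, and
$$
\frac{\int_\Omega|Eg|^2}{\|g\|_2^2}\gtrsim|\Omega|\int g\gtrsim
(R/N)^{k+1}\beta_j\theta^{-k}R^{-k}=\beta_jR^s .
$$
For $1\leq r\leq R$ we have
$$
|\Omega\cap B(z,r)|\lesssim r^{d-k}+\min\{r,R^{1/2}\}^{d-k}\,r^{k+1}R^{-(k+2)(1-s)/2}\lesssim r^\eta .
$$
Indeed, it suffices to check the second term at $r=1,R^{1/2},R$, and the last
two cases are \eqref{cond}. Therefore $d\mu=R^{n-\eta}\chi_\Omega(Rz)\,dz$
satisfies $c_\eta(\mu)\lesssim1$, and \eqref{main} forces $\gamma\leq\eta-s$.
\end{proof}

\section{Points and lines}\label{lines}
Let $K$ and $m$ be large integers. From now on $\log$, the Shannon entropy $H$
and the mutual information $I$ are taken to base $K$, and $\lambda=1/\ln K$.
Thus replacing a random variable by another, when each determines the other up
to $O(1)$ choices, changes entropies by $O(\lambda)$. We write $[a]_j$ for $a$
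rounded down, in each coordinate, to a multiple of $K^{-j}$. Intervals of
indices consist of integers.

Let $z=(x,t)\in\R^n$ and $w\in[0,1)^d\cap K^{-m}\Z^d$ be random variables taking
finitely many values. We record the line through $z$ with velocity $w$ by
$$
\ell=([t]_0,\ w,\ [x-tw]_m).
$$
Given $\eps>0$, we say that an integer $y\geq0$ is \emph{active} if
$$
\Prob(|t-t^*|\leq K^{-y-4})\leq\eps
$$
whenever $t^*$ is a function of $(\ell,[t]_y)$. We say that an integer $v\geq0$
is \emph{$j$-broad} if
$$
\Prob(\dist(w,\Pi)\leq K^{-v-1})\leq\eps
$$
whenever the $(j-1)$-plane $\Pi$ is a function of $(z,[w]_v)$.

\begin{proposition}\label{entropy}
Let $1\leq k\leq d$ and $0<\eps<s\leq1$. Let $K$ be large in terms of $\eps$ and
$n$, and then let $m$ be large. Suppose that
\begin{itemize}
\item[(i)] $[0,m)\supset A_1\supset\dots\supset A_d$, and each element of $A_j$
is $j$-broad;
\item[(ii)] $B$ is a set of integers $y\geq0$ for which both $y$ and $y+1$ are
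active, and $\#(B\cap[0,u))\geq su-2$ for $0\leq u\leq m$;
\item[(iii)] $\kappa_v\in[0,1]$, and $\sum_{u\leq v<m}\kappa_v\leq(1-s)(m-u)$
for $0\leq u\leq m$.
\end{itemize}
Then for some integer $u_0\in[0,m]$,
$$
H(z\mid\ell)+\sum_{j=1}^d\sum_{v\in A_j}\kappa_v\leq
H(z\mid[z]_{u_0})+(k+s)u_0-ksm+O(\eps m).
$$
\end{proposition}

This is an inequality of Furstenberg type. Its nearest relatives are the planar
estimates of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW}, and the
estimates for spread-out configurations in \cite{OS2} and \cite{CSWZ}. We do not
use these. Our argument is a finite version of the high entropy method of
Einsiedler and Katok \cite{EK}, in which a product structure along two
non-commuting flows gives invariance under their commutator. Here one flow slides
the point along the line, the other turns the line about the point, and the
commutator is a translation in $x$. This reduces matters to adding sets of
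scales, a device which also appears in Bourgain's work on the discretized
sum-product problem \cite{B10}.

We need four lemmas.

\begin{lemma}\label{commutator}
For each $K$ there is $\zeta>0$ with the following property. Let $T\in[0,1]$,
$W\in[0,1]^d$ and $X,Z\in\R^d$ take finitely many values, with
$$
|X-Z-TW|\leq\zeta,\qquad I(T;W,Z)\leq\zeta,\qquad I(W;T,X)\leq\zeta .
$$
Suppose that $\Prob(|T-a|\leq K^{-5})\leq\frac12$ for every $a$, and that
$\Prob(\dist(W,\Pi)\leq K^{-5})\leq\frac12$ for every $(j-1)$-plane $\Pi$. Then
$H([X]_0\mid[X]_{-1})\geq j-O(\lambda)$.
\end{lemma}

\begin{proof}
We write $\|\cdot\|$ for total variation, $\alpha+h$ for the translate of a
measure $\alpha$ by $h$, and $o(1)$ for quantities which tend to $0$ with
$\zeta$, uniformly for fixed $K$. Let $U$ be independent of everything else and
uniform on $[0,1)^d$. Let $\alpha_a$ be the law of $X+U$ given $T=a$, and
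$\nu_b$ the law of $Z+U$ given $W=b$.

The laws of $(T,W,X+U)$ and $(T,W,Z+TW+U)$ differ by $O(\zeta)$. By Pinsker's
inequality, the first changes by $o(1)$ if we make $W$ independent of $(T,X)$,
and the second changes by $o(1)$ if we make $T$ independent of $(W,Z)$. Hence
$$
\Delta(a,b)=\|\alpha_a-(\nu_b+ab)\|
$$
has mean $o(1)$ when $a$ and $b$ are drawn independently from the laws of $T$
and $W$. So $\Ex_b\Delta(a,b)=o(1)$ for all $a$ outside a set of probability
$o(1)$.

Fix such an $a$, and draw independent copies $a'$ of $T$ and $b_0,\dots,b_j$ of
$W$. With probability at least $2^{-j-1}$ we have $|a-a'|>K^{-5}$, and each
$b_i$ is further than $K^{-5}$ from the affine span of its predecessors. By
Markov's inequality there is such a choice for which all the $\Delta(a,b_i)$ and
$\Delta(a',b_i)$ are $o(1)$. Then $\alpha_a$ is within $o(1)$ of
$\alpha_{a'}+(a-a')b_i$ for each $i$, and so
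$$
\|\alpha_a-(\alpha_a+h_i)\|=o(1),\qquad h_i=(a-a')(b_i-b_0),\quad 1\leq i\leq j .
$$
The $h_i$ have length $O(1)$ and are linearly independent, quantitatively in
terms of $K$. The lattice which they generate therefore contains a $1$-separated
set of $\gtrsim K^j$ points of $B(0,CK)$, with coefficients bounded in terms of
$K$. If $\pi$ is the uniform measure on this set, then
$\|\alpha_a-\alpha_a*\pi\|=o(1)$.

Let $\Phi(\alpha)=H([Y]_0\mid[Y]_{-1})$, where $Y$ has law $\alpha$. This
functional is concave and takes values in $[0,d]$. Splitting off the common part
of two laws shows that
$|\Phi(\alpha)-\Phi(\alpha')|\leq d\|\alpha-\alpha'\|+\log2$. Every translate of
$\pi$ has $\Phi\geq j-O(\lambda)$. The same bound follows in turn for
$\alpha_a*\pi$, for $\alpha_a$, for the law of $X+U$, and for the law of $X$.
\end{proof}

We now put $P_v=x-t[w]_v$ and
$$
\rho(u,v)=H\big([P_v]_u\ \big|\ [P_v]_{u-1},\ [w]_v,\ [t]_{(u-v)_+}\big)\in[0,d].
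$$
Translating $x$ by a fixed vector changes the entropies in Proposition
\ref{entropy} by $O(\lambda)$, and at worst replaces $\eps$ by $C\eps$ in the
definition of an active integer.

\begin{lemma}\label{most}
Let $\beta>0$ and $\lambda\leq\eps$, and let $m$ be sufficiently large. After a
translation of $x$, the following holds for all but $\beta m^2$ of the pairs
$y,v\geq0$ with $y+v\leq m$. If $y$ is active and $v$ is $j$-broad, then
$\rho(y+v,v)\geq j-C_0\eps$, where $C_0$ depends only on $n$.
\end{lemma}

\begin{proof}
Write $u=y+v$ and $Q_y=x-(t-[t]_y)w$, so that
\begin{equation}\label{shear}
P_v-Q_y+[t]_y[w]_v=(t-[t]_y)(w-[w]_v)=O(K^{-u}).
\end{equation}
For a large integer $L$ define
$$
\mathcal{L}_{y,v}=([t]_y,[w]_v,[Q_y]_{u-L}),\qquad
\mathcal{P}_{y,v}=([t]_y,[w]_v,[P_v]_{u-L}).
$$
The first of these is refined as $v$ increases, and the second as $y$ increases.
Hence the following sums telescope:
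\begin{gather*}
\sum_{v\geq0}I\big([t]_{y+L};\mathcal{L}_{y,v+2L}\mid\mathcal{L}_{y,v}\big)
\leq2L\,H([t]_{y+L}\mid[t]_y)\leq2L^2,\\
\sum_{y\geq0}I\big([w]_{v+L};\mathcal{P}_{y+2L,v}\mid\mathcal{P}_{y,v}\big)
\leq2L\,H([w]_{v+L}\mid[w]_v)\leq2dL^2.
\end{gather*}
By \eqref{shear}, $\mathcal{L}_{y,v+2L}$ determines $P_v$ to within $O(K^{-u})$.
So it determines $\mathcal{P}_{y,v}$ up to $O(1)$ choices, and determines it
exactly unless a coordinate of $P_v$ is within $O(K^{-u})$ of $K^{L-u}\Z$. If we
translate $x$ by a uniformly random vector in $[0,K^L]^d$, the mean of
$H(\mathcal{P}_{y,v}\mid\mathcal{L}_{y,v+2L})$ is therefore $O(K^{-L})$. The same
is true of $H(\mathcal{L}_{y,v}\mid\mathcal{P}_{y+2L,v})$. Fix a translation for
which both are $O(K^{-L})$ on average over the pairs $(y,v)$.

Let $\mathcal{C}=(\mathcal{L}_{y,v},\mathcal{P}_{y,v})$ and
\begin{align*}
T&=K^y([t]_{y+L}-[t]_y),& X&=K^u[P_v]_{u+L},\\
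W&=K^v([w]_{v+L}-[w]_v),& Z&=K^u([Q_y]_{u+L}-[t]_y[w]_v).
\end{align*}
Then $|X-Z-TW|\lesssim K^{-L}$ by \eqref{shear}. Since $(W,Z)$ is a function of
$\mathcal{L}_{y,v+2L}$,
$$
I(T;W,Z\mid\mathcal{C})\leq
I\big([t]_{y+L};\mathcal{L}_{y,v+2L}\mid\mathcal{L}_{y,v}\big)
+H(\mathcal{P}_{y,v}\mid\mathcal{L}_{y,v+2L}),
$$
and there is a symmetric bound for $I(W;T,X\mid\mathcal{C})$. Both informations
thus have average $O(L^2/m+K^{-L})$ over the pairs. Take $L$ and then $m$ large,
and let $\zeta$ be as in Lemma \ref{commutator}. Then $|X-Z-TW|\leq\zeta$, and
for all but $\beta m^2$ pairs both informations are at most $\eps\zeta$.

Consider such a pair, with $y$ active and $v$ $j$-broad. By \eqref{shear} and
the fact that $u\leq m$, each of $(\ell,[t]_y)$ and $(z,[w]_v)$ determines
$\mathcal{C}$ up to $O(1)$ choices. So the two non-concentration conditions
hold, with $C\eps$ in place of $\eps$, whenever $t^*$ and $\Pi$ are functions of
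$\mathcal{C}$. Choose the worst $t^*$ and $\Pi$ for each value of $\mathcal{C}$.
By Markov's inequality, the hypotheses of Lemma \ref{commutator} hold
conditionally on $\mathcal{C}$, outside a set of values of $\mathcal{C}$ of
probability $O(\eps)$. Hence
$\rho(u,v)\geq H([X]_0\mid[X]_{-1},\mathcal{C})\geq j-O(\eps)$.
\end{proof}

\begin{lemma}\label{common}
If $0=v_0<v_1<\dots<v_J=m$ and $0\leq u_0\leq m$, then
$$
H(z\mid\ell)\leq H(z\mid[z]_{u_0})+u_0-\sum_{u_0<u\leq m}\max_i\rho(u,v_i)+O(\lambda Jm).
$$
\end{lemma}

\begin{proof}
Let $\mathcal{G}_v(u)=([P_v]_u,[w]_v,[t]_{(u-v)_+})$ and
$D_i(u)=H([w]_{v_{i+1}}\mid\mathcal{G}_{v_i}(u))$. Note that $D_i$ is
non-increasing in $u$. Write $v=v_i$ and $v'=v_{i+1}$. If we add $[w]_{v'}$ to
the conditioning in $\rho(u,v)$, the entropy drops by
$$
I\big([P_v]_u;[w]_{v'}\mid\mathcal{G}_v(u-1),[t]_{(u-v)_+}\big)\leq D_i(u-1)-D_i(u).
$$
Given $[w]_{v'}$ and $[t]_{(u-v)_+}$, the difference
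$P_v-P_{v'}=t([w]_{v'}-[w]_v)$ is known to within $O(K^{-u})$. So we may now
replace $P_v$ by $P_{v'}$, and then forget some digits of $t$, to obtain
$$
\rho(u,v_i)\leq\rho(u,v_{i+1})+D_i(u-1)-D_i(u)+O(\lambda).
$$
Iterating in $i$ and summing in $u$ gives
$$
\sum_{u=1}^m\max_i\rho(u,v_i)\leq\sum_{u=1}^m\rho(u,m)+\sum_{i<J}\big(D_i(0)-D_i(m)\big)+O(\lambda Jm).
$$
The variables $\mathcal{G}_v(0)$ and $([z]_0,[w]_v)$ determine each other up to
$O(1)$ choices, and $\mathcal{G}_v(m)$ is a function of $(z,[w]_v)$. Up to
$O(\lambda J)$, the first sum on the right is therefore $H(\ell\mid[z]_0,w)$,
and the second is at most $H(w\mid[z]_0)-H(w\mid z)$. Since
$H(w\mid z)=H(\ell\mid z)$, these add up to
$$
I(z;\ell\mid[z]_0)=H(z\mid[z]_0)-H(z\mid\ell)+O(\lambda).
$$
Finally $P_0=x$, so the chain rule gives
$$
H(z\mid[z]_0)\leq H(z\mid[z]_{u_0})+u_0+\sum_{u=1}^{u_0}\rho(u,0),
$$
and the lemma follows.
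\end{proof}

The last lemma is a variant of an inequality of Besicovitch \cite{Be}.

\begin{lemma}\label{sum}
Let $A\subset[0,m)$, $B\subset[0,\infty)$ and $D$ be sets of integers with
$A+B+\{0,1\}\subset D$. Suppose that $\#(B\cap[0,y))\geq sy$ for all integers
$y\geq0$, where $0<s\leq1$, and let $a=\min(A\cup\{m\})$. Then for some
$u\in[a,m]$,
$$
\#(D\cap[a,m))\geq\#(A\cap[0,u))+s(u-a)+(m-u).
$$
\end{lemma}

\begin{proof}
We have $0\in B$, so $A\subset D$. Call the elements of $[a,m)\setminus D$ gaps.
Let $u-1$ be the last gap, or let $u=a$ if there is none. We must show that
$D\setminus A$ has density at least $s$ in $[a,u)$. This interval splits into
single points of $D\setminus A$ and intervals $[p,q]$ in which $p\in A$, $q$ is
a gap, and all elements of $A$ precede all gaps.

Let $p'$ be the last element of $A$ in $[p,q]$. To each $b\in(B+1)\cap[1,q-p]$
assign $p'+b$ if this is at most $q$, and $q-b\in[p,p')$ otherwise. In the first
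case we clearly get a point of $D\setminus A$. In the second, $q-b$ is not a gap
since it precedes $p'$, and it is not in $A$ since $q\notin D$. The assignment
is injective. As $q-p\notin B$, it produces $\#(B\cap[0,q-p])\geq s(q-p+1)$
points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
By Green's arithmetic removal lemma \cite[Theorem 1.5]{G}, there is
$\beta=\beta(\eps)>0$ with the following property. If three subsets of $[0,m)$
contain at most $4\beta m^2$ solutions of $v+y=u$, then all solutions can be
destroyed by deleting at most $\eps^2m$ elements from each set. Choose $J$ with
$(1-\beta)^J\leq\eps$, and $K$ with $\lambda J\leq\eps$. Translate $x$ as in
Lemma \ref{most}.

Let $D_j$ consist of all $u\geq m$, together with those $u\in[0,m)$ for which
$\rho(u,v)\geq j-C_0\eps$ for at least $\beta m$ values of $v\in[0,m)$. These
sets decrease with $j$. Apply Lemma \ref{common} to the sequence formed by $0$,
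$m$ and $J$ independent uniformly random elements of $[0,m)$. Taking
expectations, we find that for every $u_0$,
\begin{equation}\label{popular}
H(z\mid\ell)\leq H(z\mid[z]_{u_0})+u_0-\sum_{j=1}^d\#(D_j\cap[u_0,m))+O(\eps m).
\end{equation}

By Lemma \ref{most} and the definition of $D_j$, at most $4\beta m^2$ pairs
$(v,y)\in A_j\times B$ have $v+y+\{0,1\}\not\subset D_j$. We apply the removal
lemma for each $j$, and delete from all of $A_1,\dots,A_d$ any element deleted
from one of them. This gives nested sets $A_j'\subset A_j$, a set $B'\subset B$
and sets $D_j'\supset D_j$, each differing from the original by $O(\eps^2m)$
elements, with $A_j'+B'+\{0,1\}\subset D_j'$. We may add $[m,\infty)$ to $B'$.

Let $y_0\geq0$ minimise $\#(B'\cap[0,y))-(s-\eps)y$. The minimum is at most $0$,
so $y_0=O(\eps m)$ by (ii). Now Lemma \ref{sum} applies to $A_j'$,
$(B'-y_0)\cap[0,\infty)$ and $D_j'-y_0$, with $s-\eps$ in place of $s$. By
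(iii) we have
$\sum_{v\in A_j'}\kappa_v\leq\#(A_j'\cap[0,u))+(1-s)(m-u)$ for every $u$. So,
with $a_j=\min(A_j'\cup\{m\})$,
$$
\#(D_j\cap[a_j,m))\geq\sum_{v\in A_j}\kappa_v+s(m-a_j)-O(\eps m).
$$
We have $a_1\leq\dots\leq a_d$, and we take $u_0=a_k$. It follows that
$$
\#(D_j\cap[u_0,m))-\sum_{v\in A_j}\kappa_v+O(\eps m)\geq
\begin{cases}
s(m-a_j)-(u_0-a_j)\geq sm-u_0,& j<k,\\
s(m-u_0),& j=k,\\
0,& j>k.
\end{cases}
$$
Substituting these bounds in \eqref{popular} completes the proof.
\end{proof}

\section{Weighted estimates for extension operators}
\subsection{Rates of decay}
Mattila \cite{M} showed that the rate in \eqref{main} is $\eta$ when
$\eta\leq\frac{n-1}2$, and the planar problem was completed by Wolff \cite{W}.
For $n\geq3$, after work of Erdo\u{g}an \cite{E}, Luc\`a and Rogers \cite{LR} and
others, the best lower bounds for the sphere and the paraboloid were
$$
\gamma_S(\eta)\geq\left\{\begin{array}{lll}
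\frac{n-1}2,&\frac{n-1}2\leq\eta\leq\frac n2&\mbox{Mattila \cite{M}},\\[1ex]
\frac{(n-1)\eta}n,&\frac n2\leq\eta\leq n&\mbox{Du et al.\ \cite{DGOWWZ}, Du--Zhang \cite{DZ}}.
\end{array}\right.
$$
For the paraboloid, the upper bound $(\eta+1)\frac{n-1}{n+1}$ of \cite{BBCRV} was
improved by Du \cite{Du}. Her bound meets the lower bound for $\eta\geq n-1$,
but the two differ for all $\frac{n-1}2<\eta<n-1$. Surfaces with principal
curvatures of both signs behave differently; see Barron, Erdo\u{g}an and Harris
\cite{BEH}.

Recall that $\Gamma$ was defined in \eqref{Gamma}.

\begin{theorem}\label{lower}
If $n\geq3$ and $\frac{n-1}2<\eta<n$, then $\gamma_S(\eta)\geq\Gamma(\eta)$ for
every positively curved $S$.
\end{theorem}

\begin{proposition}\label{sharp}
Let $n\geq3$ and $\frac{n-1}2<\eta<n$.
\begin{itemize}
\item[(i)] If $\eta\geq\lfloor n/2\rfloor$, then $\gamma_S(\eta)=\Gamma(\eta)$
for some positively curved $S$.
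\item[(ii)] If $n\in\{3,5\}$, or if $\eta\geq n-\lfloor\frac{n+1}3\rfloor$, then
$\gamma_S(\eta)=\Gamma(\eta)$ for the truncated paraboloid.
\end{itemize}
\end{proposition}

Theorem \ref{lower} strictly improves the lower bounds above, for the sphere as
well as the paraboloid, throughout the range $\frac{n-1}2<\eta<n-1$. For the
paraboloid in $\R^3$ the complete answer is now
$$
\gamma_S(\eta)=\left\{\begin{array}{ll}
\eta,&0\leq\eta\leq1,\\
(\eta+2)/3,&1\leq\eta\leq2,\\
2\eta/3,&2\leq\eta\leq3,
\end{array}\right.
$$
where the middle line is new.

Two things are left open. First, if $n$ is even and $\frac{n-1}2<\eta<\frac n2$,
we only know that
$$
\eta-\frac{2(2\eta-n+1)}{n+2}\leq\inf_S\gamma_S(\eta)\leq\eta-\frac{2(2\eta-n+1)}{n+4},
$$
by Theorem \ref{lower} and \cite{Du} respectively. Second, the surfaces in (i)
are merely $C^2$. We do not determine $\gamma_S$ for the sphere, nor for the
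paraboloid in all dimensions.

\begin{proof}[Proof of Proposition \ref{sharp}]
Given Theorem \ref{lower}, we need only the upper bounds. With
$k=\lfloor\eta\rfloor$ we have
\begin{equation}\label{s12}
\eta-\Gamma(\eta)=\max\{s_1,s_2\}\in(0,1),\qquad
s_1=\frac{2\eta-d}{k+2},\quad s_2=\frac{\eta+k-d}{k+1}.
\end{equation}
In case (i) we have $k\geq d/2$. Since $d-k\leq\eta\leq k+1$, Lemma
\ref{example} applies with $s=s_1$. If $k=d/2$ then $s_1\geq s_2$, and we are
done. Otherwise $k\geq n/2$. Then $k\geq2$ and $\eta\geq k\geq d-(k-1)$, so the
lemma also applies with $k-1$ in place of $k$ and $s=s_2$. In case (ii) the
upper bound of \cite[Theorem 1.2(a)--(c)]{Du} equals $\Gamma(\eta)$.
\end{proof}

\subsection{Wave packets}
Fix a small $\eps>0$, put $N=(d+1)/\eps$, and let $K$ be a large integer
depending on $\eps$ but not on $R$. Constants depending on $\eps$ will be
absorbed into powers $K^\eps$, and $\lessapprox$ denotes an inequality up to a
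factor $K^{C\eps}$. We cut $S$ into finitely many small pieces and make an affine
change of variables on each. It then suffices to treat $Eg$, where
$$
\phi\in C^2(\R^d),\qquad\|D^2\phi-\mathrm{Id}\|\leq K^{-2},\qquad
\nabla\phi\in[0,1)^d\mbox{ on the support of }g .
$$

A \emph{cap} of level $i$ is a $K$-adic cube $\tau\subset[0,1)^d$ of side
$K^{-i}$. We write $w_\tau$ for its lower corner, and set
$$
g_\tau=g\,\chi_{\{\nabla\phi\in\tau\}},\qquad
\|(x,t)\|_\tau=K^{-i}|x-tw_\tau|+K^{-2i}|t| .
$$
A \emph{tile} $T$ of level $i$ consists of such a cap, a $K$-adic interval $I$
of length $K^{2i}$ and a $K$-adic cube $Q\subset\R^d$ of side $K^i$. We think of
it as the set $\{t\in I,\ x-tw_\tau\in Q\}$, with centre $z_T$. In particular,
tiles of level $0$ are unit cubes. The amplitude of $T$ is
$$
\A(T)=\sup_z|Eg_\tau(z)|\,(1+\|z-z_T\|_\tau)^{-N}.
$$
In the variables $(K^{-i}(x-tw_\tau),K^{-2i}t)$, and after a modulation,
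$Eg_\tau$ is again an extension, and its phase satisfies the same bound on the
Hessian together with $\phi(0)=0$ and $\nabla\phi(0)=0$. Its Fourier support
lies in $B(0,C)$, so
$$
\A(T)^2\leq \frac{C_\eps}{|T|}\int|Eg_\tau(z)|^2(1+\|z-z_T\|_\tau)^{-2N}dz.
$$
Summing over the tiles of level $i$ with a given interval, and using
Plancherel's theorem in $x$, we obtain
\begin{equation}\label{energy}
K^{di}\sum_T\A(T)^2\leq C_\eps\|g\|_2^2 .
\end{equation}

We shall use the decoupling theorem of Bourgain and Demeter \cite{BD} in the
following form. Suppose that the functions $F_\tau$ on $\R^{j+1}$ have Fourier
supports within $O(K^{-2})$ of a bounded part of the paraboloid, lying over
boundedly overlapping balls of radius $O(K^{-1})$. Then
\begin{equation}\label{dec}
\Big\|\sum_\tau F_\tau\Big\|_p\lessapprox\Big(\sum_\tau\|F_\tau\|_p^2\Big)^{1/2},
\qquad p=2+\frac4j .
\end{equation}
The next lemma passes from one level to the next. The sorting of caps by
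dimension is in the spirit of \cite{BG} and \cite{DZ}.

\begin{lemma}\label{step}
Let $\T$ be a nonempty finite set of tiles of level $i$ with $\A\geq a>0$. There
are $a'>0$, integers $0\leq j\leq d$ and $Y,\Theta,b\geq1$, and finitely many
pairs $(\Y,\W)$ with the following properties.
\begin{itemize}
\item[(a)] The sets $\Y$ are disjoint subsets of $\T$, each of size $Y$, and
together they contain at least $(\ln K)^{-C}\#\T$ tiles. The sets $\W$ are
disjoint sets of tiles of level $i+1$ with $\A\geq a'$. Each $\W$ involves
$\Theta$ caps, with $b$ tiles for each cap.
\item[(b)] If $T=(\tau,I,Q)\in\Y$ and $T'=(\tau',I',Q')\in\W$, then
$\tau'\subset\tau$, $I\subset I'$ and $\|z_T-z_{T'}\|_\tau\lesssim K^2$.
\item[(c)] If $j\geq1$, at most $K^{-\eps/2}\Theta$ caps of $\W$ come within
$K^{-i-1}$ of any given $(j-1)$-plane.
\item[(d)] Let $\T'$ be the union of the sets $\W$, and define $\delta$ and $h$ by
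$$
K^{2\delta}=\frac{a^2\,\#\T}{K^da'^2\,\#\T'},\qquad K^h=\frac{a^2}{\Theta a'^2}.
$$
At most $K^{-2\delta+C\eps}Y$ tiles of any $\Y$ have the same interval. Moreover
$\delta\leq1+C\eps$ and $h\leq j\min\{1,1-\delta\}+C\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
We first assign at least half of the tiles of $\T$ to sets $\W$. For now the
parameters may depend on $\W$, and the number of tiles per cap need only lie in
$[b,2b)$. Let $\Y$ be the set of tiles assigned to $\W$, and let $Y_*$ be the
largest number of them with the same interval. We shall arrange that
\begin{equation}\label{three}
\begin{gathered}
\Theta\lesssim K^j,\qquad a\lessapprox\Theta a',\qquad a^2Y_*\lessapprox a'^2\Theta bK^d,\\
a^p\,\#\Y\lessapprox a'^p\,\Theta^{p/2}bK^{d+2}\quad\mbox{if }j\geq1,\mbox{ where }p=2+4/j .
\end{gathered}
\end{equation}

Call $T$ \emph{trivial} if $z_T$ lies in a tile $T'$ of level $i+1$ with
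$\tau'\subset\tau$ and $\A(T')\geq a$. If at least half of the tiles are
trivial, we assign each of them to such a singleton $\W=\{T'\}$, with $a'=a$ and
$j=0$. Then $Y_*\lesssim K^d$, and \eqref{three} holds.

Otherwise we use only the nontrivial tiles, and treat each pair $(\tau,I')$
separately. By rescaling we may assume that $i=0$, and that
$\phi(\xi)=|\xi|^2/2+O(K^{-2})$ and $\nabla\phi(\xi)=\xi+O(K^{-2})$ on the
support of $g$. If $T$ is nontrivial, then for each cap $\tau'$ of level $1$,
\begin{equation}\label{small}
|Eg_{\tau'}(z)|\leq C_\eps a\,(1+\|z-z_T\|_{\tau'})^N .
\end{equation}
Since $\|z\|_{\tau'}\lesssim|z|/K$, the region $|z-z_T|\geq K^\eps$ contributes
at most $C_\eps K^{d-\eps N}a<a$ to the supremum defining $\A(T)$. So
$|Eg(z_T^*)|\geq a$ at some point $z_T^*$ within $K^\eps$ of $z_T$.

Take Schwartz functions $\psi$ on $\R^d$ and $\varphi$ on $\R$ with compact
Fourier support, such that $\sum_{l\in\Z^d}\psi(\cdot-l)=1$ and $\varphi\geq1$ on
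$[-1,1]$. For $T'=(\tau',I',Q')$ put
$$
F_{T'}(x,t)=Eg_{\tau'}(x,t)\,\psi\Big(\frac{x-tw_{\tau'}-c_{Q'}}K\Big)\,
\varphi\Big(\frac{t-c_{I'}}{K^2}\Big),
$$
where $c_{Q'}$ and $c_{I'}$ are the centres. Then
$|\sum_{T'}F_{T'}(z_T^*)|\geq a$, and
\begin{equation}\label{tail}
|F_{T'}(z)|\leq C_\eps\A(T')(1+\|z-z_{T'}\|_{\tau'})^{-2N-d}.
\end{equation}
The Fourier support of $F_{T'}$ lies within $O(K^{-2})$ of the paraboloid, over
the ball $B(w_{\tau'},C/K)$.

By \eqref{small}, $\A(T')\leq C_\eps a(1+\|z_{T'}-z_T\|_{\tau'})^N$. So the tiles
with $\|z_{T'}-z_T\|_{\tau'}>K^\eps$ contribute at most $C_\eps a/K$ to
$\sum|F_{T'}(z_T^*)|$. So do the tiles with $\A(T')<K^{-d-1}a$. Every other tile
has $|z_{T'}-z_T|\lesssim K^2$ and
\begin{equation}\label{range}
K^{-d-1}a\leq\A(T')\leq K^{d+2}a .
\end{equation}
Group all tiles which satisfy \eqref{range} into blocks, according to the
$K$-adic cube of side $K^2$ which contains $z_{T'}$. For each nontrivial $T$,
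the sum of $F_{T'}(z_T^*)$ over the $O(1)$ blocks within $CK^2$ of $z_T$ has
modulus at least $a/2$.

Split each block according to the dyadic size $a'$ of the amplitude, and then
according to the dyadic size $b$ of the number of tiles per cap. Split each
resulting set of caps further, as follows. Start with $j=d$. As long as $j\geq1$
and more than a proportion $K^{-\eps}$ of the current caps come within $K^{-1}$
of some $(j-1)$-plane, keep only those caps and lower $j$ by one. When this
stops, at least a proportion $K^{-d\eps}$ of the caps remain. Set them aside and
repeat with the others. In this way each block is divided into $\lessapprox1$
sets $\W$. The caps of each lie within $O(K^{-1})$ of a $j$-plane, so that
$\Theta\lesssim K^j$, and they satisfy (c) with $K^{-\eps}$ in place of
$K^{-\eps/2}$. Write $F_\W=\sum_{T'\in\W}F_{T'}$. We assign each nontrivial $T$
to a set $\W$ in a nearby block for which $a\lessapprox|F_\W(z_T^*)|$.

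By \eqref{tail}, the part $F$ of $F_\W$ belonging to one cap satisfies
$$
\|F\|_\infty\lessapprox a',\qquad\sup_t\|F(\cdot,t)\|_2^2\lessapprox a'^2bK^d,\qquad
\|F\|_p^p\lessapprox a'^pbK^{d+2}.
$$
Since $F_\W$ has Fourier support in $B(0,C)$, we also have
$$
a^2Y_*\lessapprox\sup_t\|F_\W(\cdot,t)\|_2^2,\qquad a^p\,\#\Y\lessapprox\|F_\W\|_p^p .
$$
The first line of \eqref{three} now follows from the triangle inequality and
orthogonality in $x$. For the second, rotate so that the $j$-plane is
$\{\xi''=\xi_0''\}$. On the Fourier support, $|\xi''|^2/2$ is within $O(K^{-2})$
of its tangent at $\xi_0''$. We may therefore apply \eqref{dec} to
$(x',t)\mapsto F_\W(x',x''+t\xi_0'',t)$ and integrate in $x''$.

Finally, there are at most $(\ln K)^C$ possibilities for $j$ and the dyadic
sizes of $a'/a$, $b$, $\Theta$ and $\#\Y$. We keep the one which accounts for
the most tiles of $\T$. We then trim the sets, by at most half in each
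parameter, so that $b$, $\Theta$ and $\#\Y=Y$ are exactly constant. This gives
(a), (b) and (c), and preserves \eqref{three}. By (a), $K^{2\delta}$ equals
$a^2Y/(a'^2\Theta bK^d)$ up to a factor $(\ln K)^C$. So \eqref{three} says that
$h\leq j+C\eps$, that $Y_*\lessapprox K^{-2\delta}Y$, and that
$2h/j\leq2-2\delta+C\eps$ if $j\geq1$. Since $Y\leq K^2Y_*$, (d) follows.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{lower}]
In the notation of \eqref{s12}, fix $s$ with $\max\{s_1,s_2\}<s<1$. Let $\eps$
be sufficiently small, and then let $K$ be sufficiently large.

Suppose that $\T_0$ is a nonempty finite set of unit cubes in
$\{0\leq t<K^{2M}\}$ with $\A\geq a_0>0$, and that each ball of radius $r\geq1$
meets at most $C_1r^\eta$ of them. We claim that if $M$ is large in terms of
$\eps$, $K$ and $C_1$, then
\begin{equation}\label{claim}
a_0^2\,\#\T_0\leq C_\eps K^{2(s+\eps)M}\|g\|_2^2 .
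\end{equation}

Let us see that this suffices. Suppose that $c_\eta(\mu)=1$. Dilate $\mu$ by
$R$, multiply it by $R^\eta$, and translate it into $\{0\leq t<K^{2M}\}$, with
$K^{2M}$ comparable to $R$. (Constants in this paragraph may depend on $S$ and
$K$.) Unit cubes of mass less than $R^{-n}$, or of amplitude less than
$R^{-n}\|g\|_2$, are negligible. The others fall into $O((\ln R)^2)$ families,
in each of which the amplitudes are comparable and the masses are comparable to
$1/L$ for an integer $L\geq1$. List such a family in an order in which the
members of every dyadic cube are consecutive, and deal it cyclically into $L$
classes. Each class is an admissible $\T_0$, with $C_1$ independent of $R$.
Summing \eqref{claim} gives $\gamma_S(\eta)\geq\eta-s-\eps$, and hence the
theorem.

To prove \eqref{claim}, apply Lemma \ref{step} $M$ times. We obtain sets $\T_i$,
amplitudes $a_i$, and parameters $j_i,Y_i,\Theta_i,b_i,\delta_i,h_i$ for the
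step from $\T_i$ to $\T_{i+1}$. Let $G(m)=\sum_{i<m}\delta_i$. By
\eqref{energy},
$$
a_0^2\,\#\T_0=K^{2G(M)}K^{dM}a_M^2\,\#\T_M\leq C_\eps K^{2G(M)}\|g\|_2^2 .
$$
So we suppose that $G(M)>(s+\eps)M$, and seek a contradiction. Let $m\in[0,M]$
maximise $G(m)-sm$. Since $\delta_i\leq2$ we have $m\geq\eps M/2$, so $m$ is
large. Moreover
\begin{equation}\label{frostman}
\sum_{u\leq i<m}\delta_i\geq s(m-u),\qquad0\leq u\leq m .
\end{equation}

\smallskip\noindent\emph{A random point and line.} Choose $T_m$ uniformly from
$\T_m$. Given $T_{i+1},\dots,T_m$, take the pair $(\Y,\W)$ with $T_{i+1}\in\W$,
and choose $T_i$ uniformly from $\Y$. Let $z=(x,t)=K^{-2m}z_{T_0}$, let $w$ be
the corner of the cap of $T_m$, and define $\ell$ as in Section \ref{lines}. By
(b), $[w]_i$ is the corner of the cap of $T_i$, and $K^{2m}t$ lies in the
interval of $T_i$. Also by (b), the images of $z_{T_i}$ and $z_{T_{i+1}}$ under
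$(x,t)\mapsto x-tw$ differ by $O(K^{i+2})$. It follows that
$H(\ell\mid T_m)=O(1)$, and that $(T_{i+1},\dots,T_m)$ determines $\ell$ up to
$O(1)$ choices if $i\leq m-2$.

By (a), $Y_i\,\#\T_{i+1}\geq K^{-\eps^4}\Theta_ib_i\,\#\T_i$. Hence
\begin{equation}\label{path}
H(T_0,\dots,T_m)=\log\#\T_m+\sum_{i<m}\log Y_i
\geq\log\#\T_0+\sum_{i<m}\log(\Theta_ib_i)-\eps^4m .
\end{equation}
Given $(z,w)$, there are at most $\prod b_i$ possible sequences
$T_0,\dots,T_m$. Therefore
\begin{align*}
H(z\mid\ell)&\geq H(z\mid T_m)-O(1)\geq H(z,w)-\log\#\T_m-O(1)\\
&\geq\sum_{i<m}\log\frac{\Theta_i\,\#\T_i}{\#\T_{i+1}}-O(\eps m)
=\sum_{i<m}(2\delta_i+d-h_i)-O(\eps m).
\end{align*}
Let $\kappa_i$ be the point of $[0,1]$ nearest to $1-\delta_i$. By (d) and
\eqref{frostman} we conclude that
\begin{equation}\label{below}
H(z\mid\ell)+\sum_{i<m}j_i\kappa_i\geq(2s+d)m-O(\eps m).
\end{equation}
We next check the hypotheses of Proposition \ref{entropy}, with $s'=s-C\eps$ in
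place of $s$. Hypothesis (iii) follows from \eqref{frostman}, because
$\kappa_i\leq1-\delta_i+C\eps$.

\smallskip\noindent\emph{Broad scales.} The tile $T_i$ determines the set $\W$
containing $T_{i+1}$. So the numbers
$$
\Delta_i=\log(\Theta_ib_i)-H(T_{i+1}\mid T_0,\dots,T_i)
$$
are non-negative, and by \eqref{path} their sum is at most $\eps^4m$. Let $A_j$
be the set of $i<m$ with $j_i\geq j$ and $\Delta_i\leq\eps^3$. The second
condition excludes at most $\eps m$ indices.

Let $i\in A_j$, and let $\Pi$ be a $(j-1)$-plane determined by $(z,[w]_i)$, and
hence by $T_0,\dots,T_i$. Let $q$ be the probability that
$\dist(w,\Pi)\leq K^{-i-1}$. On this event, (c) confines $T_{i+1}$ to a
proportion $K^{-\eps/2}$ of $\W$. Hence $q\eps/2\leq\Delta_i+\log2$, which gives
$q\leq\eps$ for large $K$. So $i$ is $j$-broad, and (i) holds.

\smallskip\noindent\emph{Active scales.} Let $l\geq1$ and $i=m-1-l\geq0$, and
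suppose that $\delta_i\geq C_2\eps$, where $C_2$ is a large dimensional constant.
We claim that each $y\in\{2l-2,2l-1,2l\}$ is active. Condition on
$T_{i+1},\dots,T_m$. This fixes $[t]_y$, so a function $t^*$ of $(\ell,[t]_y)$
takes $O(1)$ values. Since $K^{2m-y-4}\leq K^{2i}$, the event
$|t-t^*|\leq K^{-y-4}$ leaves $O(1)$ possibilities for the interval of $T_i$.
By (d), its probability is at most $K^{-2\delta_i+C\eps}\leq\eps$, as claimed.

Let $B$ consist of the numbers $2l-2$ and $2l-1$ for all such $l$. By
\eqref{frostman} and the bound $\delta_i\leq1+C\eps$, there are at least
$s'(r+1)-1$ such $l$ in $[1,r]$, for each $r<m$. This gives (ii).

\smallskip
We now apply Proposition \ref{entropy} with $k=\lfloor\eta\rfloor$. The
hypothesis on $\T_0$ gives $H(z\mid[z]_{u_0})\leq\eta(2m-u_0)+O(\eps m)$.
Comparing with \eqref{below}, we find that
$$
(2s+d)m\leq\eta(2m-u_0)+(k+s)u_0-ksm+O(\eps m)
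$$
for some $u_0\in[0,m]$. This inequality is affine in $u_0$, so it holds at
$u_0=0$ or at $u_0=m$. In the first case $s\leq s_1+O(\eps)$, and in the second
$s\leq s_2+O(\eps)$. Both are false for small $\eps$, and \eqref{claim} is
proved.
\end{proof}

\subsection{Divergence sets}
Let $\alpha(r)$ be the supremum, over $f\in H^r(\R^2)$, of the Hausdorff
dimension of the set where $e^{it\Delta}f$ fails to converge to $f$ as $t\to0$.
We refer to \cite{BBCR} for the pointwise definition of the solution, and for
the case $r>1/2$. For $1/3\leq r\leq1/2$, Du and Zhang \cite{DZ} give
$\alpha(r)\leq3-3r$, while Luc\`a and Ponce-Vanegas \cite[Theorem 1]{LP} showed
that $\alpha(r)\geq4-6r$.

\begin{proposition}
If $1/3\leq r\leq1/2$, then $\alpha(r)=4-6r$.
\end{proposition}

\begin{proof}
Let $1<\eta\leq2$, let $\mu$ be a measure on the unit disc with
$c_\eta(\mu)\leq1$, and let $\hat f$ be supported where $|\xi|\sim R$. If
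$0<t(x)<1/R$ is measurable, the image of $\mu$ under $x\mapsto(x,Rt(x))$ also has
$c_\eta\leq1$. So Theorem \ref{lower} for the paraboloid in $\R^3$ gives, after
rescaling,
$$
\int\sup_{0<t<1/R}|e^{it\Delta}f|^2d\mu\leq C_\eps R^{2-\frac{\eta+2}3+\eps}\|f\|_2^2 .
$$
Lee's time localisation \cite{L} extends this estimate to $0<t<1$, exactly as in
\cite{DZ}. Summing over dyadic $R$, we see that the maximal operator maps $H^r$
to $L^2(\mu)$ for $r>(4-\eta)/6$. By Frostman's lemma, as in \cite{BBCR}, this
implies that $\alpha(r)\leq\eta$ for such $r$. Hence $\alpha(r)\leq4-6r$.
\end{proof}

\end{document}
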